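\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Cob}{\mathrm{Cob}}
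\newcommand{\Cobc}{\mathrm{Cob}^{\mathrm{c}}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Cospan}{\mathrm{Cospan}}
\newcommand{\ends}{\mathrm{ends}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\vtx}{\mathtt{V}}
\newcommand{\edg}{\mathtt{E}}

\title[Infinity properads and Gorenstein spaces]{On infinity properads and the string topology of Gorenstein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
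We identify the free infinity properad on the dioperad of non-unital commutative Frobenius algebras: it is the infinity properad of graph cobordisms with positive boundary.
We also prove a rigidity theorem for this dioperad.

It follows that the string topology of every oriented Gorenstein space, over every commutative ring spectrum, is a homotopy coherent graph field theory, and that the Gysin classes defining it are unique up to contractible choice.
Such a theory was known for Poincar\'e duality spaces.
The new cases include classifying spaces of compact Lie groups, Borel constructions of closed manifolds, and all spaces considered by F\'elix and Thomas.
Passing to homology answers a question of Naito in every characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A properad, in the sense of Vallette \cite{Val}, has operations with several inputs and several outputs, and these can be composed along any connected acyclic graph.
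A dioperad \cite{Gan} has operations of the same shape, which can be composed only along trees.
One reason for introducing infinity properads in \cite{HRY} was the hope of describing string topology \cite{CS} at the level of chains.
Chu and Hackney \cite{CH} developed the enriched theory, together with its variants for dioperads and for properads with a positive boundary condition.
They motivate the latter by the field theories of \cite{CG,God,CM,HL}.
In these theories the homology of moduli spaces of surfaces or graphs acts on the homology of a free loop space $LX$, where $X$ is a closed oriented manifold or the classifying space of a compact Lie group.

F\'elix and Thomas \cite{FT} showed that the natural common home for these examples is the class of \emph{Gorenstein spaces} \cite{FHT}.
Over a field $k$, these are the spaces for which $\Ext_{C^*(X)}(k,C^*(X))$ is one-dimensional.
They constructed a loop product and a loop coproduct for each simply-connected Gorenstein space of finite type.
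In this generality even the first relations among the operations have been hard to establish.
Naito asked whether they form a two-dimensional topological quantum field theory, and treated the rational case \cite{Nai,Wak}.
Over other fields, associativity and commutativity of the product are proved in \cite{KMN} for Poincar\'e duality spaces.
There is also a homological theory for oriented stacks \cite{BGNX}.

The strongest homotopy coherent result is due to Bianchi \cite{Bia}, who constructed a graph field theory for each oriented Poincar\'e duality space over a commutative ring spectrum $R$.
His proof uses a theorem announced by Barkan and Steinebrunner, according to which graph cobordisms classify $E_\infty$-Frobenius algebras.
A Frobenius algebra is dualizable, whereas the chains on a Gorenstein space usually are not.
Field theories on surfaces can also be obtained from smooth or proper Calabi--Yau algebras \cite{Cos,LurTFT,KTV,BSZ}.
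The group ring of $\Omega X$ is smooth for a Poincar\'e duality space and proper for $X=BG$, but for a Borel construction it is typically neither.

We answer two questions, the first by means of the second.
\begin{enumerate}
\item
Is the string topology of an arbitrary Gorenstein space a homotopy coherent field theory?
We show that it is.
For each $R$-oriented Gorenstein space $X$, the modules $R\otimes\Sigma^\infty_+\Map(K,X)$, with $K$ a finite graph, form a field theory on graph cobordisms with positive boundary (Corollary~\ref{cor field theory}).
In fact, the space of all nondegenerate coherent systems of Gysin classes is equivalent to the space of orientations of $X$ (Theorem~\ref{thm main}).
Over any field, the operations of F\'elix and Thomas are therefore part of a homological conformal field theory, and loop homology is a non-unital Batalin--Vilkovisky algebra (Corollary~\ref{cor FT}).
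\item
What is the free infinity properad on the dioperad $\Frob$ of non-unital commutative Frobenius algebras?
The free functor is constructed in \cite[\S6.1]{CH} by a localization, which gives no description of its values.
We show that it takes $\Frob$, whose operation spaces are points, to the properad of graph cobordisms with positive boundary, whose operation spaces include $\coprod_g B\mathrm{Aut}(F_g)$ (Theorem~\ref{thm free}).
This gives a universal property which involves no dualizability (Theorem~\ref{thm universal}).
\end{enumerate}

Here is how the two are related.
A graph cobordism requires a Gysin class for a restriction map $X^G\to X^K$.
If $G$ has loops, the possible classes are hard to control; for one loop on a manifold they already form the whole loop homology.
If $G$ is a tree and $K$ is finite, the map is a diagonal, and the Gorenstein condition makes the possible classes a free module of rank one over the cochains of $X$.
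The universal property reduces the problem to trees.
What remains is to choose generators of these modules coherently.
The obstructions lie in the cohomology of a category of trees, and we prove that this cohomology vanishes in positive degrees (Proposition~\ref{prop vanishing}).

\begin{remark}\label{rem scope}
Our cobordisms arise from their incoming boundary by attaching $1$-cells.
For Poincar\'e duality spaces, Bianchi also allows $0$-cells and arbitrary boundaries.
For $X=BG$, the mod $2$ homological theory of Hepworth and Lahtinen \cite{HL} also contains the disk which caps off an incoming circle.
We do not recover these additional operations.
Neither kind is available for all Gorenstein spaces; see \cite[\S1.5]{HL}.
\end{remark}

\subsection{Notation and conventions}
We work with $\infty$-categories as in \cite{HTT,HA}.
We write $\cS$ for spaces, $\Fin\subseteq\cS$ for finite sets, and $X^K$ for $\Map(K,X)$.
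The classifying space of $\mathcal C$ is $|\mathcal C|$, and $\mathcal C$ is called contractible if $|\mathcal C|$ is.
We use freely that reflective and coreflective subcategories have the same classifying space as the ambient category.
Questions of size are dealt with by enlarging the universe.

Undirected graphs are given by half-edges, so an automorphism may reverse a loop.
Directed graphs have loose ends, as in \cite[\S2]{CH}, and a vertex has \emph{type} $(m,n)$ if it has $m$ inputs and $n$ outputs.
We write $\bG$ for the properadic graphical category and $\bG_{\mathrm{sc}}$ for its full subcategory of trees.
A morphism in $\bG_{\mathrm{sc}}$ sends edges to edges and vertices to subtrees, and it is determined by its effect on edges.

\subsection{Outline}
Section~\ref{sec graphs} gives combinatorial models for spaces of graph cobordisms.
The input from Outer space is deferred to Appendix~\ref{app trees}.
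Section~\ref{sec free} proves the universal property, and Section~\ref{sec rigid} proves the rigidity theorem.
Section~\ref{sec string} applies both to Gorenstein spaces.

\subsection{Further directions}
We mention two problems which are not treated here.
\begin{itemize}[leftmargin=*]
\item \emph{Geometric constructions:}
We do not compare our higher operations with those of \cite{God} or \cite{Bia}.
By Theorem~\ref{thm main}, it would suffice to express those constructions as systems of Gysin classes.
\item \emph{Gorenstein rings:}
Sections~\ref{sec free} and~\ref{sec rigid} do not refer to string topology.
We expect them to apply to the Hochschild chains of singular commutative rings with trivial dualizing module.
\end{itemize}

\section{Categories of graphs}\label{sec graphs}

We describe spaces of graph cobordisms first by undirected graphs and then by acyclic directed graphs.

\subsection{Graph cobordisms}

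Following \cite{HL}, an \emph{h-graph} is a space equivalent to a finite graph.
Let $\cH\subseteq\cS$ be the full subcategory of h-graphs.

\begin{definition}
A map $K\to G$ is an \emph{edge extension} if it is a finite composite of equivalences and pushouts of $S^0\to *$.
Let $\Cob\subseteq\Cospan(\cS)$ be the subcategory whose objects are the h-graphs and whose morphisms from $K$ to $L$ are the cospans
\[ K\longrightarrow G\longleftarrow L \]
in which $K\to G$ is an edge extension.
It is symmetric monoidal under disjoint union.
Let $\Cob_0\subseteq\Cob$ be the full subcategory on the finite sets.
\end{definition}

The cospans with $G=K$ define a symmetric monoidal functor $\iota\colon\cH^\op\to\Cob$.
A map from a finite set to an h-graph is an edge extension exactly when it is surjective on $\pi_0$.
We write $\Cobc(m,n)\subseteq\Cob_0(m,n)$ for the space of cospans with $G$ connected.
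It is empty if $m=0$.
Otherwise it has one component for each first Betti number $g\geq0$, and the component with $g=0$ is contractible.
We write $\mu\in\Cobc(2,1)$ for the cospan $S^0\to*\leftarrow*$.

\subsection{Undirected models}

The results of this subsection are positive boundary versions of results in \cite[Theorem B]{Bia} and \cite{BZ}.
We prove them in the form that we need.

\begin{definition}\label{def trees}
Let $\pi$ be a group and $V$ a $\pi$-set.
A \emph{tree over $V$} is a simplicial tree with a $\pi$-action, containing $V$ as an invariant set of vertices, such that
\begin{itemize}
\item $\pi$ acts freely, with finitely many orbits, on the edges and on the vertices outside $V$, and
\item each vertex outside $V$ has valence at least $3$.
\end{itemize}
Let $\bY(V)$ be the category of trees over $V$ and equivariant edge collapses which are the identity on $V$.
\end{definition}

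Let $\bS$ be the category of finite connected graphs with a base vertex, all other vertices having valence at least $3$.
A morphism collapses a forest and then applies a based isomorphism.
Write $\partial\Gamma$ for the set of half-edges at the base vertex.
Cutting $\Gamma$ open at that vertex gives a graph $\Gamma^\circ$ whose univalent vertices are the elements of $\partial\Gamma$.

A morphism $\Gamma\to\Gamma'$ gives a map $\partial\Gamma'\to\partial\Gamma$, by following a half-edge back to the base vertex through the collapsed forest.
It also gives a homotopy equivalence $\Gamma^\circ\to\partial\Gamma\amalg_{\partial\Gamma'}\Gamma'^\circ$ under $\partial\Gamma$, compatibly with composition.
Hence $(\Gamma,\varphi)\mapsto K\amalg_{\partial\Gamma}\Gamma^\circ$ defines a map
\begin{equation}\label{eq moduli}
\colim_{\Gamma\in\bS}K^{\partial\Gamma}\longrightarrow\Cob(K,\varnothing),
\end{equation}
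natural in $K\in\cH$.

\begin{proposition}\label{prop moduli}
The map \eqref{eq moduli} is an equivalence.
\end{proposition}
\begin{proof}
Its fibre over $K\to G$ is the classifying space of the $\infty$-category of triples $(\Gamma,\varphi,u)$, where $\varphi\colon\partial\Gamma\to K$ and $u\colon K\amalg_{\partial\Gamma}\Gamma^\circ\simeq G$ is an equivalence under $K$.
This $\infty$-category is a product over the components of $G$, so we may assume that $G=B\pi$ with $\pi$ free of finite rank.
Each component of $K$ is aspherical and its fundamental group injects into $\pi$.
The pullback of $K$ to the universal cover of $G$ is therefore equivalent to a discrete $\pi$-set $V$, which is nonempty and has finitely many orbits.

Spaces over $G$ are equivalent to spaces with a $\pi$-action.
Under this equivalence, $(\varphi,u)$ amounts to a principal $\pi$-covering $\widetilde\Gamma^\circ\to\Gamma^\circ$ and an equivariant map from the preimage of $\partial\Gamma$ to $V$, such that the glued graph $V\cup\widetilde\Gamma^\circ$ is contractible.
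The glued graph is a tree over $V$.
Conversely, these data are recovered from a tree over $V$ by cutting along $V$ and dividing by $\pi$.
Forest collapses of $\Gamma$ correspond to morphisms of trees over $V$.
So the $\infty$-category of triples is equivalent to $\bY(V)$.
It is nonempty, since the edges of an edge extension can all be attached with their ends in $K$.
By Theorem~\ref{thm outer} it is contractible.
\end{proof}

\begin{corollary}\label{cor dense}
For each h-graph $K$, the functor $\Fin_{/K}\to(\Cob_0^\op)_{/K}$ induced by $\iota$ is cofinal.
\end{corollary}
\begin{proof}
The target is the right fibration over $\Cob_0^\op$ classified by $\Cob(K,-)$.
So the claim is that
\[ \colim_{I\in\Fin_{/K}}\Cob(I,J)\longrightarrow\Cob(K,J) \]
is an equivalence for each finite set $J$.
In other words, $K\mapsto\Cob(K,J)$ should be left Kan extended from $\Fin$.
Functors $\cH\to\cS$ with this property are closed under colimits, and they include $K\mapsto K^a$ for $a\geq0$.
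By Proposition~\ref{prop moduli},
\[ \Cob(K,J)\simeq\colim_{\Gamma\in\bS}\ \colim_{\varphi\in K^{\partial\Gamma}}\,(K\amalg_{\partial\Gamma}\Gamma^\circ)^J. \]
Distribute the $J$-fold product over the pushout.
For fixed $\Gamma$, this writes the inner colimit as a finite colimit of functors $K\mapsto K^{\partial\Gamma}\times K^a\times(\partial\Gamma)^b\times(\Gamma^\circ)^c$, each of which has the property.
\end{proof}

For a nonempty finite set $S$ and $g\geq1$, let $\bU_g(S)$ be the category of connected graphs of first Betti number $g$ whose univalent vertices are the elements of $S$ and whose other vertices have valence at least $3$.
We call the edges at $S$ \emph{legs}, and the other edges \emph{inner}.
Morphisms collapse forests of inner edges.

\begin{corollary}\label{cor legs}
Geometric realization identifies $|\bU_g(S)|$ with the component of $\Cob(S,\varnothing)$ on the connected graphs of first Betti number $g$.
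\end{corollary}
\begin{proof}
Proposition~\ref{prop moduli}, with $K=S$, gives this statement for the larger category in which the vertices in $S$ have arbitrary valence and morphisms are the forest collapses which are injective on $S$.
If $s\in S$ is not univalent, attach a new edge at $s$ and move the label $s$ to its free end.
We call this \emph{sprouting} at $s$.
Sprouting at all such $s$ is a functor to $\bU_g(S)$: the collapse of a forest is sent to the collapse of the same forest with its legs removed.
Collapsing the new edges is a natural transformation to the identity, which exhibits $\bU_g(S)$ as coreflective.
\end{proof}

\subsection{From acyclic graphs to undirected graphs}

\begin{definition}
For $m\geq1$ and $n\geq0$, let $\bA(m,n)$ be the following category.
An object is a connected acyclic directed graph with $m$ numbered inputs and $n$ numbered outputs, in which every vertex has at least one input.
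A morphism $\Gamma\to\Gamma'$ exhibits $\Gamma$ as the result of substituting a tree into each vertex of $\Gamma'$.
\end{definition}

Thus a morphism contracts a forest of inner edges and then inserts some vertices of type $(1,1)$.
It induces an equivalence between the cospans realizing $\Gamma$ and $\Gamma'$.
The next statement is an unstable relative of the comparisons between oriented and ordinary graph complexes in \cite{Wil,Ziv}; for ribbon graphs, see \cite{KTV}.

\begin{proposition}\label{prop acyclic}
Geometric realization gives an equivalence $|\bA(m,n)|\to\Cobc(m,n)$.
\end{proposition}

The main step concerns a fixed graph $\Gamma_0\in\bU_g(m\amalg n)$.
Regard its legs as loose ends.
Insert a new vertex, called a \emph{peak}, in each inner edge and each input leg, and direct both halves towards the peak.
Direct the output legs outwards, and call the result $\Gamma_0^+$.
The peaks on the input legs will be called \emph{roots}.
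Let $\Pi$ be the set of forests $\Phi$ of inner edges of $\Gamma_0^+$ such that $\Gamma_0^+/\Phi$ is acyclic and has an input at each vertex.
We order $\Pi$ by inclusion.

\begin{lemma}\label{lem heights}
The poset $\Pi$ is contractible.
\end{lemma}
\begin{proof}
A \emph{height} is a positive real function $h$ on the vertices of $\Gamma_0^+$ which weakly increases along each inner edge.
Let $\Phi(h)$ be the set of inner edges on which $h$ is constant.
A set $\Phi$ is of this form exactly when $\Gamma_0^+/\Phi$ is acyclic.
We have $\Phi(h)\in\Pi$ if and only if
\begin{enumerate}[(a)]
\item $\Phi(h)$ contains no cycle, and
\item each vertex $v$ is joined to a root by an undirected path on which $h\leq h(v)$.
\end{enumerate}
Indeed, if every vertex of the quotient has an input, then we can descend from $v$ to a root.
A vertex of the quotient with no input is a component of a sublevel set which contains no root.

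Let $H$ be the space of heights $h<1$ satisfying (a) and (b).
The closure of the set of all heights $h<1$ is a convex polytope, and $H$ is a union of its open faces, one for each element of $\Pi$.
A union of open faces deformation retracts onto the subcomplex of the barycentric subdivision spanned by their barycentres.
Hence $H\simeq|\Pi|$.

We now construct a particular $f\in H$.
Choose an input leg of $\Gamma_0$, attached to a vertex $v_0$, and a spanning tree of $\Gamma_0$.
On the vertices of $\Gamma_0$, let $f$ take values in $(0,\frac12)$ and increase strictly along the tree away from $v_0$.
Give a peak on an edge of the tree the larger of the two adjacent values.
Give the root on the chosen leg the value $f(v_0)$, and give all other peaks the value $\frac34$.
Then (b) holds.
Moreover $f$ is not constant on any inner edge of $\Gamma_0$, so (a) holds.

We claim that $\min(h,tf)\in H$ for all $h\in H$ and $t>0$.
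It is a height.
It satisfies (b), because its sublevel sets contain those of $h$ and of $tf$.
For (a), suppose that it is constant, with value $c$, on an inner edge of $\Gamma_0$ with peak $p$.
One of the functions $h$ and $tf$ takes the value $c$ at $p$.
At the two ends of the edge that function is both at most $c$ and at least $c$, so it is constant on the edge.
It is therefore $h$.
Since a cycle in $\Gamma_0^+$ is a union of inner edges of $\Gamma_0$, any cycle in $\Phi(\min(h,tf))$ lies in $\Phi(h)$.
This proves the claim.

Let $t$ run linearly from $1/\min f$ to $\min h$.
This deforms the identity of $H$ to the map $h\mapsto(\min h)f$, which factors through the interval $\{tf\mid0<t<1\}\subseteq H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop acyclic}]
Both sides decompose according to the first Betti number $g$.
For $g=0$ the corolla is a terminal object.
Fix $g\geq1$ and let $\bA_g$ be the corresponding part of $\bA(m,n)$.

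Call an inner edge a \emph{hair} if it separates off a tree with no loose ends.
A graph in $\bA_g$ has no hairs exactly when it has no vertices of type $(1,0)$.
Repeatedly contracting the edge into such a vertex contracts all hairs and stays in $\bA_g$.
A morphism to a graph without hairs must contract every hair.
So the graphs without hairs form a reflective subcategory.

Inside it, let $\bA_g^{\mathrm{red}}$ consist of the graphs which also have no vertices of type $(1,1)$.
In such a graph, a subtree with one input and one output is a single edge: all its vertices would be bivalent, hence of type $(2,0)$, and then it would have no output.
It follows that erasing the vertices of type $(1,1)$ is a coreflection onto $\bA_g^{\mathrm{red}}$.

Each vertex of a graph in $\bA_g^{\mathrm{red}}$ has type $(2,0)$ or valence at least $3$.
Erasing the former and forgetting directions defines a functor $F\colon\bA_g^{\mathrm{red}}\to\bU_g(m\amalg n)$ compatible with geometric realization.
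Consider a morphism $\Gamma_0\to F(\Gamma)$.
Each inner edge of $\Gamma_0$ is collapsed, or becomes a directed edge of $\Gamma$, or becomes two edges meeting at a vertex of type $(2,0)$.
These cases amount to contracting both, one, or neither of its halves in $\Gamma_0^+$.
An input leg falls under one of the last two cases.
Hence the comma category $\Gamma_0\downarrow F$ is equivalent to $\Pi$.
By Lemma~\ref{lem heights} and Quillen's Theorem A, $|F|$ is an equivalence.
Now apply Corollary~\ref{cor legs}.
\end{proof}

\section{The free \texorpdfstring{$\infty$}{infinity}-properad on the Frobenius dioperad}\label{sec free}

We now turn the combinatorial models into universal properties, first for $\Cob_0$ and then for $\Cob$.

\subsection{Properads and symmetric monoidal \texorpdfstring{$\infty$}{infinity}-categories}\label{subsec recall}

We use two comparison theorems.

First, let $\mathbf{Prpd}$ be the operad with colors $(m,n)$ whose operations are connected acyclic graphs, composed by substitution.
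Let $\mathbf{DOpd}$ be its suboperad of trees.
By \cite[\S\S3.2, 3.3 and 7.1]{CH}, their algebras in $\cS$ are equivalent to the Segal presheaves on $\bG$, respectively $\bG_{\mathrm{sc}}$, whose value on the edge is a point.
These equivalences are compatible with restriction.
We call such objects \emph{monochrome} $\infty$-properads and $\infty$-dioperads.
The value of $Q$ on a graph is the product of the spaces $Q(m,n)$ over its vertices.

Second, call a symmetric monoidal functor $\mathcal P\to\mathcal Q$ \emph{equifibered} if the square formed by it and the two tensor product functors is cartesian.
Barkan and Steinebrunner \cite{BS} prove that complete Segal presheaves on $\bG$ are equivalent to symmetric monoidal $\infty$-categories $\mathcal P$ equifibered over $\Cospan(\Fin)$.
The operations are the morphisms lying over connected cospans, and they are composed in $\mathcal P$.
They also prove that the resulting functor from $\infty$-properads to symmetric monoidal $\infty$-categories has a right adjoint.
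Its value on $\cD$ has the objects of $\cD$ as colors, and all morphisms between tensor products as operations.
Restricting to one color $A$ gives a monochrome $\infty$-properad $\End_A$ with
\[ \End_A(m,n)=\Map_{\cD}(A^{\otimes m},A^{\otimes n}). \]

The functor $\pi_0\colon\Cob_0\to\Cospan(\Fin)$ is equifibered, since a splitting of $\pi_0G$ is the same as a splitting of $G$.
Thus $\Cobc$ is a monochrome $\infty$-properad under gluing.
Symmetric monoidal functors $\Cob_0\to\cD$ taking the point to $A$ are equivalent to maps $\Cobc\to\End_A$.

\begin{definition}
Let $\Frob$ be the monochrome dioperad with $\Frob(m,n)=*$ for $m\geq1$ and $\Frob(0,n)=\varnothing$.
Let $\Frob_1\subseteq\Frob$ consist of the operations with $m=1$.
\end{definition}

Algebras over $\Frob$ are commutative Frobenius algebras with a counit but no unit.
The contractible cobordisms give a map of $\infty$-dioperads $\Frob\to\Cobc$.

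\subsection{The universal property}

\begin{theorem}\label{thm free}
The map $\Frob\to\Cobc$ exhibits $\Cobc$ as the free $\infty$-properad on $\Frob$.
Consequently, symmetric monoidal functors $\Cob_0\to\cD$ taking the point to $A$ are equivalent to maps of $\infty$-dioperads $\Frob\to\End_A$.
Restriction to $\Fin^\op$ corresponds to restriction to $\Frob_1$.
\end{theorem}
\begin{proof}
The free functor is operadic left Kan extension along $\mathbf{DOpd}\to\mathbf{Prpd}$ \cite[\S3.1.3]{HA}.
Its value on $Q$ at the color $(m,n)$ is the colimit of $\Gamma\mapsto\prod_vQ(v)$.
Here $\Gamma$ runs over the connected acyclic graphs with $m$ inputs and $n$ outputs, and morphisms are substitutions of trees.
For $Q=\Frob$ the product is a point if every vertex has an input, and is empty otherwise.
So the colimit is empty for $m=0$, and is $|\bA(m,n)|$ for $m\geq1$.
The comparison map to $\Cobc(m,n)$ glues contractible cobordisms according to $\Gamma$, so it is geometric realization.
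It is an equivalence by Proposition~\ref{prop acyclic}.

A connected acyclic graph with exactly one input at each vertex is a tree.
The same formula therefore shows that the free $\infty$-properad on $\Frob_1$ is $\Frob_1$ itself.
This is the subproperad of $\Cobc$ corresponding to $\Fin^\op\subseteq\Cob_0$.
\end{proof}

We pass from finite sets to h-graphs by Kan extension.
This is the strategy used for Frobenius algebras with unit in \cite{Cos,BSZ,BZ}.

\begin{definition}
A symmetric monoidal functor $A\colon\cH^\op\to\cD$ is \emph{continuous} if, for all $K\in\cH$ and $D\in\cD$, the object $D\otimes A(K)$ is the limit of the objects $D\otimes A(I)$ over $I\in(\Fin_{/K})^\op$.
\end{definition}

\begin{theorem}\label{thm universal}
Let $A\colon\cH^\op\to\cD$ be continuous.
Restriction gives an equivalence between
\begin{enumerate}
\item the space of symmetric monoidal extensions of $A$ along $\iota\colon\cH^\op\to\Cob$, and
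\item the space of extensions of $\Frob_1\to\End_{A(*)}$ to a map of $\infty$-dioperads $\Frob\to\End_{A(*)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm free}, the second space is that of extensions of $A|_{\Fin^\op}$ to $\Cob_0$.

Equip presheaves on $\cD^\op$ with Day convolution, and let $y$ be the Yoneda embedding.
Let $\cV$ be the localization at the maps $\colim_Iy(D\otimes A(I))\to y(D\otimes A(K))$.
These maps are stable under tensoring with representables, so $\cV$ is presentably symmetric monoidal.
Representables are local by continuity, so $\cD^\op\to\cV$ is fully faithful.
As $\iota$ and its restriction to $\Fin^\op\to\Cob_0$ are essentially surjective, neither space of extensions changes if we replace $\cD$ by $\cV^\op$.
We now regard $A$ as a functor $\cH\to\cV$.
It is left Kan extended from $\Fin$.

Let $\mathcal A_0\subseteq\mathcal A$ be a full symmetric monoidal subcategory.
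Operadic left Kan extension of $\cV$-valued lax symmetric monoidal functors along this inclusion is computed by ordinary left Kan extension.
Indeed, tensoring together the entries of a list reflects the operadic comma category onto the ordinary one.
So restriction identifies the lax symmetric monoidal functors on $\mathcal A$ which are left Kan extended from $\mathcal A_0$ with all lax symmetric monoidal functors on $\mathcal A_0$.

Apply this to $\Fin\subseteq\cH$ and to $\Cob_0^\op\subseteq\Cob^\op$.
By Corollary~\ref{cor dense}, a functor on $\Cob^\op$ is left Kan extended from $\Cob_0^\op$ if and only if its restriction to $\cH$ is left Kan extended from $\Fin$.
Hence lax symmetric monoidal extensions of $A$ to $\Cob^\op$ are equivalent to such extensions of $A|_{\Fin}$ to $\Cob_0^\op$.
By essential surjectivity, all of these extensions are strong.
\end{proof}

\section{Rigidity of the Frobenius dioperad}\label{sec rigid}

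In this section we compute the space of maps from $\Frob$ to a dioperad whose operations are all invertible in a suitable sense.
For rational cochains on a manifold, the absence of obstructions at the level of trees was observed by Johnson-Freyd \cite{JF}.
There it holds for degree reasons, which are not available over a ring spectrum.

\subsection{The cohomology of the category of trees}

Let $\bT\subseteq\bG_{\mathrm{sc}}$ consist of the trees with at least one input at each vertex, and let $\bT_1$ consist of those with exactly one.
Both contain the edge, and both are sieves.
The Segal presheaves of $\Frob$ and $\Frob_1$ are the corresponding subobjects of the terminal presheaf.
Thus, for a monochrome $\infty$-dioperad $Q$,
\begin{equation}\label{eq maps}
\Map(\Frob,Q)\simeq\lim_{\bT^\op}Q,\qquad\Map(\Frob_1,Q)\simeq\lim_{\bT_1^\op}Q.
\end{equation}

Write $\ends(\Gamma)$ for the disjoint union of the inputs and the outputs of $\Gamma$, so that the edge has two ends.
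Given $\Gamma'\to\Gamma$, the tree $\Gamma$ is obtained from the image of $\Gamma'$ by grafting a branch, possibly a single edge, onto each end.
Sending an end of $\Gamma$ to the branch containing it gives a map $\ends(\Gamma)\to\ends(\Gamma')$.
Each branch grafted onto an input contains an input of $\Gamma$.

Let $\bW$ be the category of pairs $(S,I)$ of finite sets with $\varnothing\neq I\subseteq S$, where a morphism $(S,I)\to(S',I')$ is a map $f\colon S\to S'$ with $f(I)\supseteq I'$.
We have defined a functor $p\colon\bT^\op\to\bW$, which sends a tree to its ends and its inputs.
It restricts to a functor from $\bT_1^\op$ to the full subcategory $\Fin_*\subseteq\bW$ of pairs with $|I|=1$.
The first step of the next proof follows an argument of Walde \cite{Wal} for rooted and undirected trees.

\begin{lemma}\label{lem ends}
Let $F$ be a functor from nonempty finite sets to a complete $\infty$-category.
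Then
\[ \lim_{\bT^\op}F\circ\ends\simeq\lim_{[n]\in\mathbf\Delta}F(\{0,\dots,n\})\qquad\text{and}\qquad\lim_{\bT_1^\op}F\circ\ends\simeq F(*). \]
\end{lemma}
\begin{proof}
We first show that $E\to p_*p^*E$ is an equivalence for each functor $E$ on $\bW$, so that restriction along $p$ preserves limits.
Fix $w=(S,I)$.
Let $\mathbf C$ be the category of pairs $(\Gamma,f\colon w\to p\Gamma)$, with morphisms directed as in $\bT$.
Then $p_*p^*E(w)$ is the limit of $E(p\Gamma)$ over $\mathbf C^\op$.
Let $\mathbf C_0\subseteq\mathbf C$ consist of the pairs with $f$ invertible.

Given $(\Gamma,f)$, graft onto each end $e$ a corolla whose other ends are the elements of $f^{-1}(e)$, those in $I$ being inputs.
Each new vertex has an input, because $f(I)$ contains the inputs of $\Gamma$.
This gives an object of $\mathbf C_0$.
A morphism from $(\Gamma,f)$ to an object of $\mathbf C_0$ extends uniquely to it, by sending each new vertex to the corresponding branch.
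So $\mathbf C_0$ is reflective, and the limit may be computed over $\mathbf C_0^\op$.
There the diagram is constant with value $E(w)$, and $\mathbf C_0$ has the corolla as an initial object.
This proves the claim.
The same argument applies to $\bT_1^\op\to\Fin_*$.
As $\Fin_*$ has the initial object $*$, the second formula follows.

Next, the forgetful functor from $\bW$ to nonempty finite sets is initial.
Indeed, the category of triples $(S',I',f\colon S'\to S)$ reflects, by $(S',I',f)\mapsto(S,f(I'),\id)$, onto the opposite of the poset of nonempty subsets of $S$, which is contractible.
Finally, the functor from $\mathbf\Delta$ to nonempty finite sets is initial.
Its comma category over $S$ is the category of simplices of the nerve of the indiscrete groupoid on $S$.
\end{proof}

For an abelian group $B$, define a presheaf $B^{\vtx}$ on $\bT$ as follows.
Its value on $\Gamma$ is the group of functions $x$ from the vertices of $\Gamma$ to $B$.
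A morphism $f\colon\Gamma'\to\Gamma$ acts by $(f^*x)(v')=\sum_{v\in f(v')}x(v)$.

\begin{proposition}\label{prop vanishing}
We have $H^i(\bT;B^{\vtx})=0=H^i(\bT_1;B^{\vtx})$ for $i>0$.
Evaluation at the corollas of types $(2,1)$ and $(1,0)$ identifies $H^0(\bT;B^{\vtx})$ with $B\times B$.
Evaluation at the second of these identifies $H^0(\bT_1;B^{\vtx})$ with $B$.
\end{proposition}
\begin{proof}
An element of $H^0$ is a function $x(m,n)$ of the type which is additive under composition.
On $\bT$ these are the functions $(m-1)a+(1-n)b$, where $a=x(2,1)$ and $b=x(1,0)$.
On $\bT_1$ only the second term occurs.

Let $B^{\edg}$ be the presheaf of functions on all edges, including the loose ones.
It is the right Kan extension of $B$ from the edge, so its cohomology is $B$ in degree $0$.
Define $\partial\colon B^{\edg}\to B^{\vtx}$ by letting $(\partial z)(v)$ be the sum of $z$ over the inputs of $v$ minus its sum over the outputs.
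This is natural, because the inner edges of a subtree cancel.
It is surjective, because each tree in $\bT$ is connected and has a loose end.
Let $Z$ be its kernel.

An element of $Z(\Gamma)$ is a flow on $\Gamma$.
A flow on a tree is determined by the amounts entering at the ends, and the only constraint is that these sum to zero.
The flow through an edge is the total amount entering on one side of it.
So, writing $B[S]=\bigoplus_SB$, we have exact sequences of presheaves
\[ 0\to Z\to B^{\edg}\to B^{\vtx}\to0,\qquad0\to Z\to B[\ends]\to B\to0. \]
The first gives $H^i(B^{\vtx})\cong H^{i+1}(Z)$ for $i>0$.

Now apply Lemma~\ref{lem ends} in the derived $\infty$-category of abelian groups.
On $\bT_1$ the map $B[\ends]\to B$ is an isomorphism on cohomology, so $Z$ is acyclic.
On $\bT$ the constant presheaf has cohomology $B$ in degree $0$.
The normalized complex of the cosimplicial group $[n]\mapsto B[\{0,\dots,n\}]$ is $B\xrightarrow{\cong}B$, so $B[\ends]$ is acyclic.
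Hence the cohomology of $Z$ is concentrated in degree $1$.
\end{proof}

\subsection{The rigidity theorem}

\begin{definition}\label{def torsor}
Let $B_0,B_1,\dots$ be abelian groups.
A monochrome $\infty$-dioperad $Q$ is a \emph{torsor} over $B_*$ if, for $m\geq1$ and $n\geq0$, we are given
\begin{itemize}
\item a simply transitive action of $B_0$ on the nonempty set $\pi_0Q(m,n)$, and
\item isomorphisms $\pi_j(Q(m,n),q)\cong B_j$ for all $j\geq1$ and all $q$, compatible with transport along paths.
\end{itemize}
We require that permutations of inputs and outputs preserve these data.
We also require that each composition of two operations is $B_0$-equivariant in either variable on $\pi_0$, and induces addition $B_j\times B_j\to B_j$ on $\pi_j$.
\end{definition}

\begin{theorem}\label{thm rigid}
If $Q$ is a torsor, then the evaluation maps
\[ \Map(\Frob,Q)\to Q(2,1)\times Q(1,0),\qquad\Map(\Frob_1,Q)\to Q(1,0) \]
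are equivalences.
In particular, the space of extensions of any map $\Frob_1\to Q$ to $\Frob$ is equivalent to $Q(2,1)$.
\end{theorem}
\begin{proof}
We treat the first map; the second is handled in the same way.
Regard $Q$ as a presheaf on $\bT$, and let $Q_j$ be its objectwise $j$-truncation, so that $Q_{-1}=*$ and $Q\simeq\lim_jQ_j$.
By \eqref{eq maps}, it suffices to show by induction that $\lim Q_j\to Q_j(2,1)\times Q_j(1,0)$ is an equivalence.

Fix a point of $\lim Q_{j-1}$, and let $F$ be the fibre of $Q_j\to Q_{j-1}$ over it.
By Definition~\ref{def torsor}, $F$ is a $B_0^{\vtx}$-torsor if $j=0$, and a $j$-gerbe banded by $B_j^{\vtx}$ if $j\geq1$.
Such objects are classified by $H^{j+1}(\bT;B_j^{\vtx})$; see \cite{Gir} for $j\leq1$ and \cite[\S7.2.2]{HTT} for $j\geq2$.
This group vanishes by Proposition~\ref{prop vanishing}, so $F$ is the Eilenberg--Mac Lane presheaf $K(B_j^{\vtx},j)$.
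Therefore $\pi_i\lim F\cong H^{j-i}(\bT;B_j^{\vtx})$.
The same proposition now shows that $\lim F\to F(2,1)\times F(1,0)$ is an equivalence, which completes the inductive step.
\end{proof}

As a first application we construct the twist which appears in string topology.
A grouplike $E_\infty$-space $P$ has a delooping $BP$, which we view as a symmetric monoidal $\infty$-category with one object.

\begin{corollary}\label{cor twist}
Evaluation at $\mu$ is an equivalence from the space of symmetric monoidal functors $\Cob\to BP$ extending the trivial functor on $\cH^\op$ to $P$.
\end{corollary}
\begin{proof}
The trivial functor is continuous, since $\Fin_{/K}$ has an initial object and so is contractible.
The endomorphism dioperad of the object of $BP$ is a torsor over $\pi_*P$.
Apply Theorems~\ref{thm universal} and~\ref{thm rigid}.
\end{proof}

This reflects the theorem of Galatius \cite{Gal} that the groups $\mathrm{Aut}(F_g)$ have the same stable homology as the symmetric groups.
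We write $G\mapsto\omega^G$ for the functor corresponding to $\omega\in P$.
If $G$ is obtained from $K$ by attaching $e$ edges, then $\omega^G\simeq\omega^{\otimes e}$.

\begin{example}\label{ex det}
Let $k$ be a commutative ring, $P=\Pic(Hk)$ and $\omega=\Sigma^{-d}k$.
The groups $H_1(G,K;\mathbb Z)$ are free, and composition of cobordisms gives short exact sequences of them.
Their determinants, placed in degree equal to the rank, thus define a symmetric monoidal functor to the delooping of the groupoid of graded lines.
By Corollary~\ref{cor twist}, $\omega^G\simeq(\det H_1(G,K;\mathbb Z))^{\otimes-d}\otimes k$.
This is the usual determinant twist.
\end{example}

\section{String topology of Gorenstein spaces}\label{sec string}

Fix a commutative ring spectrum $R$, and let $P=\Pic(R)$.
For a space $Z$, write $R[Z]=R\otimes\Sigma^\infty_+Z$ and $\Loc(Z)=\Fun(Z,\Mod_R)$.
We use the same symbol for a module and for the associated constant local system.
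Pullback $f^*$ has a left adjoint $f_!$ and a right adjoint $f_*$.
Both satisfy base change, and $f_!$ satisfies the projection formula.
We write $C^*(Z;E)$ for the limit of $E\in\Loc(Z)$.

\subsection{Gorenstein spaces}

Let $\Delta\colon X\to X\times X$ be the diagonal, and put $D_X=(\mathrm{pr}_1)_*\Delta_!R\in\Loc(X)$.
Its value at a point $x$ is
\[ D_X(x)\simeq C^*(X;x_!R)\simeq R[\Omega_xX]^{h\Omega_xX}. \]
This is the $R$-linear form of Klein's dualizing spectrum \cite{Kle}.
The following definition adds a K\"unneth condition to the Gorenstein condition for $R[\Omega X]\to R$ studied in \cite{FHT,DGI}.

\begin{definition}\label{def gorenstein}
A space $X$ is \emph{$R$-Gorenstein} if, for each $x\in X$, the module $D_X(x)$ is invertible and the canonical map
\begin{equation}\label{eq assembly}
D_X(x)\otimes N\longrightarrow C^*(X;x_!N)
\end{equation}
is an equivalence for $N=R[\Omega_xX]^{\otimes j}$ and all $j\geq1$.
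An \emph{orientation} with value $\omega\in P$ is an equivalence $\omega\simeq D_X$ in $\Loc(X)$.
We identify it with its adjoint $\delta\colon\omega\to\Delta_!R$ in $\Loc(X\times X)$.
If $\omega=\Sigma^{-d}R$, we call $d$ the \emph{dimension}.
\end{definition}

\begin{proposition}\label{prop examples}\leavevmode
\begin{enumerate}
\item Finitely dominated Poincar\'e duality spaces are $R$-Gorenstein.
\item If a compact Lie group $G$ acts smoothly on a closed manifold $M$, then $M_{hG}$ is $R$-Gorenstein.
An $R$-orientation of the virtual bundle $TM-\mathfrak g$ on $M_{hG}$ gives an orientation of dimension $\dim M-\dim G$.
\item\label{item FHT} Let $k$ be a field and let $X$ be simply-connected, with $H_*(X;k)$ of finite type.
If $\Ext^*_{C^*(X)}(k,C^*(X))$ is one-dimensional and lies in degree $d$, then $X$ is $Hk$-Gorenstein and orientable of dimension $d$.
\end{enumerate}
\end{proposition}
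\begin{proof}
The map \eqref{eq assembly} is an equivalence for all $N$ if $N\mapsto C^*(X;x_!N)$ preserves colimits.
This holds when $X$ is finitely dominated.
For a Poincar\'e duality space, $D_X$ is the $R$-linearized Spivak fibration \cite{Kle}, so (1) follows.

By Atiyah duality, $R[G]\otimes N$ is coinduced from $S^{\mathfrak g}\otimes N$.
Thus $C^*(BG;y_!N)\simeq S^{\mathfrak g}\otimes N$ for $y\in BG$, and $D_{BG}$ is the adjoint sphere bundle \cite{Kle}.
Let $f\colon M_{hG}\to BG$ be the projection and $y=f(x)$.
Limits over $M$ commute with colimits, so $f_*x_!N\simeq y_!(D_M(x)\otimes N)$.
Hence $C^*(M_{hG};x_!N)\simeq S^{\mathfrak g-T_xM}\otimes N$, naturally in $x$ and $N$.
This gives (2).

In (3), the Eilenberg--Moore theorem says that the dual $x_*k$ of $x_!k$ is the local system $k\otimes_{C^*(X)}k_X$, where $k_X$ is the constant system.
The stalks of $x_!k$ are of finite type, so $x_!k$ is in turn the dual of $x_*k$.
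Therefore
\begin{equation}\label{eq koszul}
D_X(x)\simeq\Hom_{\Loc(X)}(x_*k,k_X)\simeq\Hom_{C^*(X)}(k,C^*(X))\simeq\Sigma^{-d}k,
\end{equation}
as in \cite{FHT}.
Each $N=k[\Omega X]^{\otimes j}$ is a sum $\bigoplus_{i\geq0}\Sigma^iN_i$ with the $N_i$ finite-dimensional vector spaces.
After tensoring with a bounded below object, this sum is also a product.
Since $C^*(X;-)$ preserves products, \eqref{eq assembly} is an equivalence.
Finally, $D_X$ is constant because $X$ is simply-connected and $\Pic(Hk)$ is a $1$-type.
\end{proof}

Let $\Delta_m\colon X\to X^m$ be the diagonal.
For $\omega\in P$ and $m\geq1$, consider the mapping spectrum
\[ O(m)=\Hom_{\Loc(X^m)}(\omega^{\otimes(m-1)},(\Delta_m)_!R). \]
Given $y\in O(m)$ and $z\in O(m')$, let $i\colon X^m\to X^{m+m'-1}$ apply $\Delta_{m'}$ to the $j$th coordinate.
We define $y\circ_jz\in O(m+m'-1)$ to be the composite
\[ \omega^{\otimes(m+m'-2)}\xrightarrow{\ z\ }i_!\,\omega^{\otimes(m-1)}\xrightarrow{\ i_!y\ }(\Delta_{m+m'-1})_!R, \]
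where the first map is the pullback of $z$, tensored with $\omega^{\otimes(m-1)}$.

The graded ring $\Lambda=\pi_*C^*(X;R)$ acts on $\pi_*O(m)$ through endomorphisms of $R\in\Loc(X)$.
Permutations of the coordinates act $\Lambda$-linearly, and $y\circ_jz$ is $\Lambda$-linear in $y$.
By the projection formula, the action of $a\in\Lambda$ is also multiplication by its pullback along any projection $X^m\to X$.
Such multiplications commute, in the graded sense, with all maps of local systems.
So $y\circ_jz$ is $\Lambda$-linear in $z$ as well.
The next lemma is the analogue for local systems of \cite[Theorem 12]{FT}.

\begin{lemma}\label{lem rank one}
Suppose that $X$ is $R$-Gorenstein and admits an orientation with value $\omega$.
Then $\pi_*O(m)$ is a free $\Lambda$-module on one generator of degree $0$.
Composites of such generators are generators, and the generators in $\pi_0O(2)$ are exactly the orientations.
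\end{lemma}
\begin{proof}
Let $\delta$ be an orientation.
We claim that $-\circ_j\delta\colon O(m)\to O(m+1)$ is an equivalence.
We may take $j=1$.
Let $i\colon X^m\to X^{m+1}$ repeat the first coordinate, and let $q\colon X^{m+1}\to X^m$ forget the second.
For $E\in\Loc(X^m)$, the class $\delta$ gives a natural map
\[ \theta_E\colon\omega\otimes q^*E\longrightarrow i_!R\otimes q^*E\simeq i_!E. \]
Take $E=(\Delta_m)_!R$.
Naturality gives $y\circ_1\delta=\theta_E\circ(\omega\otimes q^*y)$.
So it suffices to show that the adjoint $\omega\otimes E\to q_*i_!E$ is an equivalence.
At a point with first coordinate $x$, the stalk $N$ of $E$ is zero or $R[\Omega_xX]^{\otimes(m-1)}$.
The adjoint at that point is the orientation $\omega\otimes N\simeq D_X(x)\otimes N$ followed by \eqref{eq assembly}.
This proves the claim.

As $\pi_*O(1)=\Lambda$, the module $\pi_*O(m)$ is free on an iterated composite $\delta_m$ of copies of $\delta$.
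If $y$ is a generator, then so is $y\circ_j\delta_{m'}$, by associativity and the claim.
Bilinearity gives the same for any two generators.
Finally, $O(2)\simeq\Hom_{\Loc(X)}(\omega,D_X)$, and the equivalences are the multiples of $\delta$ by units.
\end{proof}

\subsection{Systems of Gysin classes}

We need a symmetric monoidal $\infty$-category in which a morphism is a span together with a Gysin class.
Constructions of this kind with parametrized modules also underlie \cite{Bia}.

\begin{lemma}\label{lem B}
There is a symmetric monoidal $\infty$-category $\cB$ over $\Span(\cS)$ with the following properties.
\begin{enumerate}
\item Objects are pairs $(Z,E)$ with $E\in\Loc(Z)$, and the tensor product is the external one.
A morphism $(Z,E)\to(W,F)$ is a span $Z\xleftarrow{r}Y\xrightarrow{s}W$ together with a map $E\to r_!s^*F$.
Morphisms are composed using base change.
\item There is a symmetric monoidal functor $\lambda\colon\cB\to\Mod_R$ which sends such a morphism to
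\[ \colim_ZE\longrightarrow\colim_Ys^*F\longrightarrow\colim_WF. \]
\item The assignments $Z\mapsto(Z,R)$ and $N\mapsto(*,N)$ are symmetric monoidal functors from $\cS$ and from $\Mod_R$.
The second is a section of $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathrm{Cat}^t$ be the cartesian monoidal $\infty$-category of $\infty$-categories which have a terminal object, and all functors between them.
Let $\mathcal E\to\mathrm{Cat}^t$ be the cartesian fibration classified by $\Fun(-,\Mod_R)$.
It is symmetric monoidal under the external product, by monoidal unstraightening \cite{Ram}.
Its fibre $\Mod_R$ over the terminal category is a reflective subcategory.
The reflection takes a diagram to its colimit, that is, to its value on the terminal object.
This is compatible with tensor products, so the reflection is symmetric monoidal \cite[Proposition 2.2.1.9]{HA}.

The unit of the symmetric monoidal $(\infty,2)$-category of spans \cite{Hau} corepresents a lax symmetric monoidal functor $\Span(\cS)\to\mathrm{Cat}^t$, given by $Z\mapsto\cS_{/Z}$.
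Pull back $\mathcal E$ along it, as an $\infty$-operad.
Let $\cB$ be the full suboperad on the colimit-preserving functors $\cS_{/Z}\to\Mod_R$, which are the same as local systems on $Z$.

An operation from $(Z_i,E_i)_i$ to $(W,F)$ is a span $\prod Z_i\xleftarrow{r}Y\xrightarrow{s}W$ and a natural transformation between two functors on $\prod\cS_{/Z_i}$.
Both functors preserve colimits in each variable.
So the transformation is equivalent to its restriction to $\prod Z_i$, which is a map $\boxtimes_iE_i\to r_!s^*F$.
Hence $\cB$ is symmetric monoidal and (1) holds.
Let $\lambda$ be the composite $\cB\to\mathcal E\to\Mod_R$.
It is lax symmetric monoidal, and it is strong because colimits commute with external products.

For (3), the first functor arises from the cartesian lifts of the maps $Z\to*$ at the unit of $\cB$; these lifts are closed under tensor products.
The second is the inclusion of the fibre over the unit of $\Span(\cS)$, on which $\lambda$ is an equivalence.
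\end{proof}

If $\mathcal X$ is a symmetric monoidal $\infty$-category under $P$, we write $\mathcal X/P=\mathcal X\otimes_P*$ for its homotopy orbits.
This is a symmetric monoidal $\infty$-category over $BP$.
It has the objects of $\mathcal X$, and a morphism from $x$ to $y$ consists of an element $\ell\in P$ and a map $\ell\otimes x\to y$.

\begin{definition}
An \emph{$\omega$-twisted graph field theory} is a symmetric monoidal functor $F\colon\Cob\to\Mod_R/P$ lifting the functor $G\mapsto\omega^G$ to $BP$.
\end{definition}

Such a theory provides maps $\omega^G\otimes F(K)\to F(L)$, coherently in the cobordism $G$.
They assemble into actions
\[ \Bigl(\colim_{G\in\Cob(K,L)}\omega^G\Bigr)\otimes F(K)\longrightarrow F(L) \]
of the twisted chains on the moduli spaces.
These actions are coherently compatible with gluing and with disjoint union.

\begin{construction}\label{constr gys}
Fix a space $X$ and $\omega\in P$.
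Mapping into $X$ turns a cobordism into a span $X^K\xleftarrow{r}X^G\xrightarrow{s}X^L$.
Together with $\omega^G$, this gives a symmetric monoidal functor $\Cob\to\Span(\cS)\times BP$.
By Lemma~\ref{lem B}, the assignment $K\mapsto(X^K,R)$ lifts $\iota$ to a symmetric monoidal functor
\[ \tilde\iota\colon\cH^\op\longrightarrow\Cob\times_{\Span(\cS)\times BP}\cB/P. \]
Let $\Gys$ be the full subcategory on its image.
A morphism from $K$ to $L$ in $\Gys$ is a cobordism $G$ together with a \emph{Gysin class} $\omega^G\to r_!R$ in $\Loc(X^K)$.
\end{construction}

\begin{definition}
A \emph{system of Gysin classes} for $(X,\omega)$ is a symmetric monoidal section of $\Gys\to\Cob$ under $\cH^\op$.
Its value on $\mu$ is a map $\omega\to\Delta_!R$.
We call the system \emph{nondegenerate} if this map is an orientation.
\end{definition}

\subsection{The main theorem and its consequences}

\begin{theorem}\label{thm main}
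Let $R$ be a commutative ring spectrum, $X$ an $R$-Gorenstein space, and $\omega\in\Pic(R)$.
Evaluation at $\mu$ is an equivalence from the space of nondegenerate systems of Gysin classes for $(X,\omega)$ to the space of orientations $\omega\simeq D_X$.
\end{theorem}

We record the consequences first, and give the proof in \S\ref{subsec proof}.

\begin{corollary}\label{cor field theory}
An $R$-Gorenstein space $X$ with an orientation $\delta$ of value $\omega$ determines an $\omega$-twisted graph field theory $F_X$ with the following properties.
\begin{enumerate}
\item The restriction of $F_X$ to $\cH^\op$ is the functor $K\mapsto R[X^K]$.
\item Suppose that $G$ is obtained from $K$ by attaching one edge.
Then the operation of $K\to G\leftarrow L$ is the composite
\[ \omega\otimes R[X^K]\longrightarrow R[X^G]\longrightarrow R[X^L], \]
where the first map is induced by the pullback of $\delta$ along the evaluation $X^K\to X\times X$ at the ends of the edge.
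\end{enumerate}
\end{corollary}
\begin{proof}
Compose the section determined by $\delta$ with $\Gys\to\cB/P\to\Mod_R/P$.
Then (1) holds by construction.
Composing with $\iota(\varnothing\to L)$ shows that the Gysin class of a cobordism depends only on $K\to G$.
In (2), this map is also the incoming leg of the composite of $\iota(S^0\to K)$ with $\mu$.
The Gysin class of that composite is the pullback of $\delta$.
\end{proof}

Call an open-closed surface cobordism \emph{positive} if each component has nonempty incoming boundary, and also has nonempty outgoing or free boundary.
Such a surface is built on its incoming boundary from $1$-handles.
Passing to underlying cospans therefore gives a symmetric monoidal functor from positive cobordisms to $\Cob$.
So $F_X$ restricts to an open-closed topological conformal field theory with value $R[LX]$ on the circle and $R[X]$ on the interval.
For $R=Hk$ and $X$ of dimension $d$, its closed part consists of coherent chain maps
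\[ C_*(B\mathrm{Diff}_\partial(\Sigma);\det\nolimits^{\otimes-d})\otimes C_*(LX;k)^{\otimes p}\longrightarrow C_*(LX;k)^{\otimes q}, \]
by Example~\ref{ex det}.

\begin{corollary}\label{cor FT}
Let $k$ be any field, and let $X$ be a simply-connected Gorenstein space of dimension $d$ with $H_*(X;k)$ of finite type.
Up to sign conventions, the loop product and loop coproduct of F\'elix and Thomas are the pair of pants operations in a homological conformal field theory of degree $d$ on positive cobordisms, and this theory lifts to chains.
In particular, they satisfy the relations of a two-dimensional topological quantum field theory without unit and counit, and $H_{*+d}(LX;k)$ is a non-unital Batalin--Vilkovisky algebra.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop examples}\eqref{item FHT} we can choose an orientation $\delta$ and take the homology of $F_X$.
We must identify the two operations.

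F\'elix and Thomas choose a generator $\Delta^!$ of the one-dimensional vector space $\Ext^d_{C^*(X\times X)}(C^*(X),C^*(X\times X))$.
Given $E\to X\times X$ with pullback $E'\to X$, they extend scalars along the Eilenberg--Moore equivalence.
This gives the unique $C^*(E)$-linear map $C^*(E')\to\Sigma^dC^*(E)$ compatible with $\Delta^!$; see \cite{FT} or \cite[\S2]{KMN}.
The product and the coproduct are then given by the formula in Corollary~\ref{cor field theory}(2), for an edge joining two circles and for a chord of one circle.

Applying $\Hom_{\Loc(E)}(-,k)$ to the pullback of $\delta$ also gives $C^*(E)$-linear maps $C^*(E')\to\Sigma^dC^*(E)$, naturally in $E$.
For $E=\{x\}\times X$ this map is the image of the orientation under \eqref{eq koszul}, so it is nonzero.
Hence the map for $E=X\times X$ is nonzero, and after rescaling $\delta$ it is $\Delta^!$.
By uniqueness, the two constructions agree.

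The last assertion follows by restricting to $H_0$ of the moduli spaces, and to genus zero surfaces with one outgoing circle \cite{Get}.
\end{proof}

\begin{remark}
Let $X$ be the classifying space of a finite or a compact connected Lie group, and let $R=Hk$.
The fibres of $X^G\to X^K$ are powers of the group, and $\delta$ restricts to a fundamental class on each fibre of $\Delta$.
Thus each Gysin class restricts to a fundamental class on each fibre.
In any family of cobordisms, the Gysin map is then the transfer or integration along the fibre.
So $F_X$ lifts the operations of Chataur and Menichi \cite{CM} on positive cobordisms, up to the choice of orientations.
\end{remark}

\subsection{Proof of Theorem~\ref{thm main}}\label{subsec proof}

\begin{lemma}\label{lem continuous}
The functors $\iota\colon\cH^\op\to\Cob$ and $\tilde\iota\colon\cH^\op\to\Gys$ are continuous.
\end{lemma}
\begin{proof}
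For h-graphs $K'$, $L$ and $K$, we must show that
\[ \Gys(K',L\amalg K)\longrightarrow\lim_{I\in(\Fin_{/K})^\op}\Gys(K',L\amalg I) \]
is an equivalence.
All of these spaces lie over $\Gys(K',\varnothing)$ and the indexing category is contractible, so we may check this on fibres.
A Gysin class does not involve the outgoing boundary.
Over a point with underlying graph $G$, the map is therefore $G^{L\amalg K}\to\lim_IG^{L\amalg I}$.
This is an equivalence because $K\simeq\colim_{I\in\Fin_{/K}}I$.
The proof for $\Cob$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
If there is no orientation with value $\omega$, then both spaces are empty.
So suppose that there is one.

The functor $\Gys\to\Cob$ induces a map between the endomorphism dioperads of the point.
Let $Q'$ be its pullback along the canonical map from $\Frob$.
By Lemma~\ref{lem continuous}, Theorem~\ref{thm universal} applies to both $\tilde\iota$ and $\iota$.
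Taking fibres over the identity of $\Cob$, we find that systems of Gysin classes are equivalent to extensions to $\Frob$ of the map $\Frob_1\to Q'$ given by $\tilde\iota$.

The space $Q'(m,n)$ consists of the Gysin classes on the contractible cobordism $G$ from $m$ points to $n$ points.
A choice of equivalence $\omega^G\simeq\omega^{\otimes(m-1)}$ identifies it with $\Omega^\infty O(m)$.
By Lemma~\ref{lem B}(1), feeding an output of $z$ into the $j$th input of $y$ gives $y\circ_jz$, up to a unit of $\pi_0R$ which accounts for these choices.
Likewise, up to such units, permutations of the inputs permute the coordinates of $X^m$ and permutations of the outputs act trivially on homotopy groups.
In particular, permutations are $\Lambda$-linear and compositions are $\Lambda$-bilinear on homotopy groups.

Let $Q(m,n)\subseteq Q'(m,n)$ be the union of the components which generate $\pi_*O(m)$ over $\Lambda$.
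By Lemma~\ref{lem rank one}, these spaces are nonempty and form a subdioperad $Q$.
The group $\Lambda_0^\times$ acts simply transitively on $\pi_0Q(m,n)$.
For $j\geq1$, multiplication by $q$ gives an isomorphism
\[ \Lambda_j\cong\pi_jO(m)\cong\pi_j(Q(m,n),q). \]
In each variable separately, composition underlies a map of spectra.
So on $\pi_j$ at $(q,q')$ it is given by
\[ (aq,a'q')\longmapsto(aq)\circ q'+q\circ(a'q')=(a+a')(q\circ q'). \]
Hence $Q$ is a torsor over $\Lambda_0^\times,\Lambda_1,\Lambda_2,\dots$.

The map $\Frob_1\to Q'$ picks out identity maps of $R\in\Loc(X)$, so it lands in $Q$.
Every operation of $\Frob$ is a composite of operations in $\Frob_1$ and copies of $\mu$.
An extension $\Frob\to Q'$ thus lands in $Q$ if and only if its value on $\mu$ does.
By Lemma~\ref{lem rank one}, $Q(2,1)$ is the space of orientations.
So the nondegenerate systems are the extensions of $\Frob_1\to Q$ to $\Frob$.
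By Theorem~\ref{thm rigid}, evaluation at $\mu$ identifies the space of these with $Q(2,1)$.
\end{proof}

\appendix
\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}

\section{Trees with prescribed vertices}\label{app trees}
\setcounter{theorem}{0}

This appendix proves the statement used in Proposition~\ref{prop moduli}.

\begin{theorem}\label{thm outer}
Let $\pi$ be a free group of finite rank and $V$ a nonempty $\pi$-set with finitely many orbits.
If $\bY(V)$ is nonempty, then it is contractible.
\end{theorem}

We deduce it from the contractibility of Outer space, due to Culler and Vogtmann \cite{CV}, and of its relative version, due to Guirardel and Levitt \cite{GLa,GLb}.
Their results say the following.
Write $\pi=\pi_1*\dots*\pi_p*F$ with all $\pi_i$ nontrivial, and assume that $\pi$ has rank at least $2$ if $p=0$.
Consider the minimal simplicial $\pi$-trees without bivalent vertices, whose edge stabilizers are trivial and whose nontrivial vertex stabilizers are the conjugates of the $\pi_i$.
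Then the poset of these trees, ordered by collapse, is contractible.

\begin{proof}[Proof of Theorem~\ref{thm outer}]
A tree over a nonempty set $V$ is the convex hull of $V$, so there is at most one morphism between any two objects of $\bY(V)$.
If $\pi$ has rank at most $1$ and $V$ is a single free orbit, then $\bY(V)$ is equivalent to a point or to a single arrow.
We exclude this case.
We allow $V=\varnothing$ when the rank is at least $2$, and induct on the number of free orbits in $V$.

Suppose that there are none.
A nontrivial element of $\pi$ fixes at most one vertex of a tree over $V$, so $V$ is identified with the set of nontrivial vertex stabilizers.
By Bass--Serre theory, these are the conjugates of the factors $\pi_i$ in a decomposition as above.
A tree over $V$ is cocompact and has no univalent vertices, hence is minimal.
Thus $\bY(V)$ is equivalent to the poset just described.

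Now let $V=V'\amalg\pi x$, where the orbit of $x$ is free.
Sprout equivariantly at $\pi x$, as in the proof of Corollary~\ref{cor legs}.
This shows that the trees in which $x$ is univalent form a coreflective subcategory $\bY'\subseteq\bY(V)$.
Given such a tree, delete the orbit of $x$ and of its edge, and erase the bivalent vertices outside $V'$ which this creates.
The result is a tree $T$ over $V'$, together with the vertex or edge $c$ of $T$ to which $x$ was attached.
As $\pi$ acts freely on the edges and on the vertices outside $V'$, the pair $(T,c)$ determines the original tree, and every pair occurs.

A morphism $(T,c)\to(T',c')$ is a collapse $T\to T'$ such that $c'$ is a face of the image of $c$.
Hence $\bY'$ is the Grothendieck construction of the functor which sends $T\in\bY(V')$ to its poset of cells, ordered by reverse inclusion.
Each of these posets is contractible, because $T$ is a tree.
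Therefore $|\bY'|\simeq|\bY(V')|$, which is contractible by induction.
\end{proof}

\end{document}
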